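\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumptions}[theorem]{Assumptions}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Rc}{\mathcal R}
\newcommand{\A}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\veps}{\varepsilon}

\begin{document}
\title[Conservation laws with commuting Jacobians]{Systems of two conservation laws with commuting Jacobians in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider hyperbolic systems of two conservation laws in two space dimensions whose flux Jacobians commute. Under a generic nonlinearity condition, and with no restriction on the coupling, we prove that a sequence of small oscillation with entropy productions compact in $H^{-1}_{loc}$ is strongly compact. This is a two-dimensional counterpart of DiPerna's theorem. The proof straightens the kinetic equation of each characteristic family by Lipschitz coordinates built from the other family. For systems with straight wave curves we obtain global entropy solutions, as vanishing viscosity limits, for all measurable data of small oscillation. We also show that periodic entropy solutions of small oscillation decay to their mean.
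\end{abstract}
\maketitle

\section{Introduction}
In one space dimension there are several ways to construct global entropy solutions of hyperbolic systems of conservation laws. They rest on estimates of the total variation \cite{Gl,GL,BB} or, for two equations, on DiPerna's compactness theorem \cite{Di}. In several dimensions both tools are missing. Rauch \cite{Ra} showed that the variation of small solutions can be bounded by a multiple of the initial variation only if the Jacobians of the fluxes commute. This singles out the commuting systems as the natural first class for a multidimensional existence theory.

Our subject is the Cauchy problem
\begin{equation}\label{pde}
\partial_tU+\partial_{X_1}F_1(U)+\partial_{X_2}F_2(U)=0,\qquad U(0,\cdot)=U_0,
\end{equation}
where $X\in\R^2$, $U(t,X)\in\R^2$ and $DF_1\,DF_2=DF_2\,DF_1$. Under a generic condition on the characteristic speeds we show that a Young measure generated by approximate solutions is a Dirac mass as soon as its support is small (Theorem \ref{compact}). If the wave curves are straight lines, the maximum principle supplies this smallness. Then \eqref{pde} has a global entropy solution for every measurable $U_0$ of small oscillation (Theorem \ref{existence}). For the other commuting systems the convergence of the viscous approximations is reduced to a bound for their oscillation, which we do not prove. Uniqueness and higher dimensions are not treated.

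The following is known about this problem. Dafermos \cite{Da} observed that commuting systems of two equations have as many entropies as in one dimension, and proved $L^p$ stability estimates for admissible solutions of small oscillation. Frid and LeFloch \cite{FL} proved uniqueness for commuting systems in a class of locally regular $BV$ solutions. Both results presuppose the solution. For the Keyfitz--Kranzer system, which splits into a scalar law and transport equations, existence is due to Ambrosio and De Lellis \cite{AD}; see \cite{BS} for a recent viscous approach. The same system shows that commutativity alone gives neither well-posedness in $L^\infty$ \cite{Br} nor $BV$ bounds \cite{DL}. For multidimensional scalar equations compactness follows from velocity averaging \cite{LPT}. In two dimensions it can also be derived from the div-curl lemma and a bound for the time derivative, see \cite{TRB} and, for a triangular system, \cite{KRT}. Systems of two equations have kinetic formulations too \cite{PT}, but in general the transport velocity depends on the solution. This has prevented the use of averaging lemmas even in one dimension, see the discussion in \cite{AMT}. To our knowledge the literature contains no compactness or existence theorem for the fully coupled systems considered here.

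Small amplitude does not make the coupling a perturbation. If $w,z$ are the Riemann invariants, then in suitable space-time coordinates the set $\{w>\xi\}$ is transported with the velocity
\[
(1,\ p\xi^2+c_0z+\dots,\ \xi+\dots).
\]
The term $p\xi^2$ has to destroy the oscillations in the second direction, and it is much smaller than the rough term $c_0z$. We show that $z$ is close to a derivative of a Lipschitz function and remove the rough term by a change of variables. The accuracy reached for one family improves the accuracy for the other, and three rounds suffice.

We use several known techniques: the singular entropies of Perthame and Tzavaras \cite{PT}, the Fourier splitting of \cite{GLPS} combined with regularity in the kinetic variable as in \cite{JP}, Lipschitz truncation \cite{AF}, compositions of flows in the manner of H\"ormander \cite{Ho}, and a square function estimate of Christ and Journ\'e \cite{CJ}.

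Section 2 contains the assumptions and notations, and the kinetic equations are derived in Section 3. Section 4 collects three estimates for periodic functions. The potentials that define the new coordinates are constructed in Section 5 and used in Section 6 to estimate the level sets of the Riemann invariants. Compactness follows in Section 7, existence in Section 8 and decay in Section 9. One technical lemma is proved in the Appendix.

\section{Notations and basic relations for commuting systems}
Suppose that the Jacobians commute and that \eqref{pde} is strictly hyperbolic in some direction. Then $DF_1$ and $DF_2$ have common eigenvectors, and locally there are common Riemann invariants.

\begin{assumptions}\label{ass}
Let $\Rc=[w_-,w_+]\times[z_-,z_+]$. The map $(w,z)\mapsto U(w,z)$ is a smooth diffeomorphism of a neighbourhood of $\Rc$ onto an open subset of $\R^2$. The fluxes are smooth there, and
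\[
DF_i\,U_w=\lambda_iU_w,\qquad DF_i\,U_z=\mu_iU_z\qquad(i=1,2).
\]
On $\Rc$ the vectors $\lambda=(\lambda_1,\lambda_2)$ and $\mu=(\mu_1,\mu_2)$ satisfy
\begin{align}
\det(\lambda_w,\lambda_{ww})&\ne0,&\det(\mu_z,\mu_{zz})&\ne0,\label{curv}\\
\det(\lambda_w,\mu-\lambda)&\ne0,&\det(\mu_z,\mu-\lambda)&\ne0.\label{trans}
\end{align}
\end{assumptions}

We identify $U$ with $(w,z)$, and we measure diameters in the maximum norm of $(w,z)$. Convexity and Hessians always refer to the conserved variables.

In two dimensions each field loses genuine nonlinearity in some direction, and \eqref{curv} says that this degeneracy is simple. Some such condition is necessary for compactness. Indeed, if $k\cdot\lambda(w,z_0)=c$ for all $w$ and some $k\neq0$, then $w=\phi(k\cdot X-ct)$, $z=z_0$ is a solution for every profile $\phi$. Condition \eqref{trans} says that both fields are genuinely nonlinear in the direction in which their speeds coincide.

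\begin{example}\label{ex}
Let $U=(u_1,u_2)=(w+z,wz)$ and
\[
F_1=(u_1^2-u_2,\ u_1u_2),\qquad F_2=(u_1^3-2u_1u_2,\ u_1^2u_2-u_2^2).
\]
The first flux is that of the Leroux system. Here $\lambda=(2w+z,\,3w^2+2wz+z^2)$, and $\mu$ arises by exchanging $w$ and $z$. We find $\det(\lambda_w,\lambda_{ww})=12$ and $\det(\lambda_w,\mu-\lambda)=2(w-z)^2$. So Assumptions \ref{ass} hold on every rectangle in $\{w<z\}$. Each speed depends on both invariants, and the wave curves are the lines $u_2=c(u_1-c)$.
\end{example}

\subsection{Entropies}
Put $\Lambda=(1,\lambda)$ and $M=(1,\mu)$, and define $a,b$ by $U_{wz}=aU_w+bU_z$. Equating the mixed derivatives of $F_i$ gives
\begin{equation}\label{compat}
\Lambda_z=a(M-\Lambda),\qquad M_w=b(\Lambda-M).
\end{equation}
For given $F_1$ one may prescribe $\lambda_2(\cdot,z_0)$ and $\mu_2(w_0,\cdot)$ freely and solve \eqref{compat} to obtain a commuting flux $F_2$. If $F_1$ is strictly hyperbolic and genuinely nonlinear, then \eqref{curv} and \eqref{trans} at $(w_0,z_0)$ exclude only a proper algebraic set of $2$-jets of these two functions. In this sense the assumptions are generic.

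An \emph{entropy current} is a smooth map $Q:\Rc\to\R^3$ whose first component $\eta$, the entropy, satisfies
\begin{equation}\label{current}
Q_w=\eta_w\Lambda,\qquad Q_z=\eta_zM .
\end{equation}
By \eqref{compat} the integrability condition is the single equation
\begin{equation}\label{goursat}
\eta_{wz}=a\eta_w+b\eta_z,\qquad\text{that is,}\qquad D^2\eta(U_w,U_z)=0 .
\end{equation}
This linear equation can be solved with compatible Goursat data on two lines $w=const$ and $z=const$, and the solution depends smoothly on parameters.

The symbol $\dv$ always denotes the divergence in all three independent variables. We study measurable functions $U_n:G\to\Rc$ on an open set $G\subset\R^3$ such that
\begin{equation}\label{H}
\{\dv Q(U_n)\}_n\ \text{ is precompact in }H^{-1}_{loc}(G)\ \text{ for every entropy current }Q.
\end{equation}

\subsection{Periodic functions and changes of variables}
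For a function on $\R^3$ that is periodic with respect to a lattice $\Gamma$ we write $\langle f\rangle$ for the mean value and $\|f\|=\langle|f|^2\rangle^{1/2}$. No constant below depends on the lattice. A \emph{potential} is a function in $H^1_{loc}(\R^3)$ with periodic gradient.

\begin{lemma}\label{piola}
Let $y=x-\Psi(x)$, where the components of $\Psi$ are potentials and $\Psi$ has Lipschitz constant at most $1/2$. Let $J=\det\nabla y$. Periodic functions and potentials in $x$ correspond to periodic functions and potentials in $y$, for another lattice, and the norms $\|\cdot\|$ are equivalent with absolute constants. If $B,R$ are periodic $L^2$ vector fields with $\dv B=\dv R$, then
\[
\dv_y\big(J^{-1}(B\cdot\nabla)y\big)=\dv_yR',\qquad\|R'\|\le C\|R\| .
\]
\end{lemma}
\begin{proof}
The map $y$ is bi-Lipschitz, and $y(x+\gamma)=y(x)+\langle\nabla y\rangle\gamma$ for $\gamma\in\Gamma$. This gives the first claim. For the second, test the equation with $\phi\circ y$ and put $R'=J^{-1}(R\cdot\nabla)y$.
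\end{proof}

\section{Derivation of the kinetic equations}
We first pass to periodic sequences.

\begin{lemma}\label{local}
Let $U_n$ satisfy \eqref{H} and generate the Young measure $(\nu_x)_{x\in G}$. For almost every $x_0$ there are $\mathbb Z^3$-periodic functions $V_n:\R^3\to\Rc$ whose distributions converge weakly to $\nu_{x_0}$, such that $\dv Q(V_n)\to0$ in $H^{-1}(\R^3/\mathbb Z^3)$ for every entropy current $Q$.
\end{lemma}
\begin{proof}
It suffices to treat countably many currents that are dense among all currents in the supremum norm. Let $\bar Q$ be the weak limit of $Q(U_n)$. Then $\dv(Q(U_n)-\bar Q)\to0$ in $H^{-1}_{loc}$. Let $x_0$ be a Lebesgue point of $x\mapsto\int\phi\,d\nu_x$ for all continuous $\phi$. On the open unit cube $K$ a diagonal sequence $V_n(x)=U_{k_n}(x_0+r_nx)$, $r_n\to0$, generates the constant Young measure $\nu_{x_0}$ and satisfies $\dv Q(V_n)\to0$ in $H^{-1}(K)$.

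Extend $V_n$ periodically. The fields $B_n=Q(V_n)-\bar Q(x_0)$ are bounded and tend weakly to zero. Hence $\dv(\zeta B_n)\to0$ in $H^{-1}(\R^3/\mathbb Z^3)$ for $\zeta\in C_c^\infty(K)$. By the choice of $\zeta$ we can make $\|(1-\zeta)B_n\|$ arbitrarily small, uniformly in $n$.
\end{proof}

Until Section 7 we fix such a measure $\nu=\nu_{x_0}$ and assume that its support has diameter at most $\delta$, where $\delta$ is small. We project $V_n$ onto the smallest rectangle containing the support, which changes $V_n$ by a null sequence in $L^2$. We write $V_n=(w,z)$ and suppress the index $n$. After a translation, $0$ is a median of both marginals of $\nu$:
\begin{equation}\label{median}
\nu(\pm w>0)\le\tfrac12,\qquad\nu(\pm z>0)\le\tfrac12 .
\end{equation}
The constants in $\lesssim$ and $O(\cdot)$ depend only on the system and on $\Rc$. By compactness of $\Rc$ they do not depend on the position of this origin.

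Let $e_1=\Lambda(0,0)$ and $e_2=M(0,0)$. By \eqref{trans} the planes $\spn(\Lambda,\Lambda_w)$ and $\spn(M,M_z)$ at the origin meet in a line which does not lie in $\spn(e_1,e_2)$. Let $e_3$ be a unit vector on it. From now on the coordinates $x=(x_1,x_2,x_3)$ of space-time and the components of vectors refer to the basis $e_1,e_2,e_3$.

At the origin $\Lambda^2_w=0$ and $\Lambda^3_w\ne0$, while $\Lambda^2_{ww}\ne0$ by \eqref{curv}. Near the origin we may therefore take $(\Lambda^3/\Lambda^1)(w,0)$ as the new invariant $w$. Then
\begin{equation}\label{normal}
\Lambda(w,0)/\Lambda^1(w,0)=(1,\ pw^2+O(w^3),\ w),\qquad|p|\gtrsim1 .
\end{equation}
We reparametrize $z$ in the same way. This preserves \eqref{current} and \eqref{median}. After enlarging $\delta$ by a bounded factor we may assume that $\delta$ is dyadic, that is, a power of $1/2$, and that
\[
\omega:=\max(|w|,|z|)\le\delta .
\]
Let $\chi_\xi(w)=\one_{\{0<\xi<w\}}-\one_{\{w<\xi<0\}}$. We denote by $O_k$ smooth functions of $(\xi,w,z)$ that vanish to order $k$ at the origin.

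\begin{lemma}\label{kinetic}
There are smooth functions $\rho=1+O_2$ and $v=(1,v_2,v_3)$ of $(\xi,w,z)$ with
\begin{equation}\label{vel}
v_2=p\xi^2+(c_0+c_1\xi)z+c_2z^2+O_3,\qquad v_3=\xi+c_3z^2+O_3,
\end{equation}
such that for $|\xi|\le\delta$
\begin{equation}\label{kin}
\dv\big(\chi_\xi(w)\,\rho\,v\big)=\dv R_\xi .
\end{equation}
Here $\|R_\xi\|\lesssim1$, and $\|R_\xi\|\to0$ as $n\to\infty$ whenever $\xi\ne0$ and $\nu(w=\xi)=0$. The same holds, with other constants, after exchanging $w$ with $z$ and $x_1$ with $x_2$.
\end{lemma}
\begin{proof}
We begin in the invariants used before the reparametrization. Let $\theta(\xi;\cdot)$ solve \eqref{goursat} with $\theta(\xi;w,0)=1$ and $\theta(\xi;\xi,z)=\exp\int_0^za(\xi,z')\,dz'$. Let $\Theta(\xi;\cdot)$ be its current, normalized by $\Theta(\xi;\xi,0)=\Lambda(\xi,0)$. By \eqref{current} we have $\Theta(\xi;w,0)=\Lambda(\xi,0)$. On the line $w=\xi$ equation \eqref{compat} gives $(\theta\Lambda)_z=\theta_zM$, so $\Theta=\theta\Lambda$ there. It follows that
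\[
Q(w,z)=\int_0^w\phi(\xi')\,\Theta(\xi';w,z)\,d\xi'
\]
satisfies \eqref{current} for every smooth $\phi$.

Let $\phi$ be a mollifier concentrating at $\xi\ne0$. Then $Q\to\chi_\xi(w)\Theta(\xi;\cdot)$ boundedly, and uniformly outside any neighbourhood of $\{w=\xi\}$. If $\nu(w=\xi)=0$, Lemma \ref{local} yields $\dv(\chi_\xi\Theta)\to0$ in $H^{-1}$.

Now divide $\theta$ and $\Theta$ by $\Lambda^1(\xi,0)$ and pass to the new invariants. Let $R_\xi$ be the gradient part in the Helmholtz decomposition of $\chi_\xi\Theta$, with mean zero. The value $\Theta(\xi;w,0)$ is given by \eqref{normal} with $\xi$ in place of $w$. Since $\theta_w=0$ for $z=0$, we get from \eqref{current} at the origin
\[
\Theta_z=\theta_ze_2,\quad\Theta_{z\xi}=\theta_{z\xi}e_2,\quad\Theta_{zw}=\theta_{wz}e_1,\quad\Theta_{zz}=\theta_{zz}e_2+\theta_zM_z\in\spn(e_2,e_3).
\]
Taylor's formula proves the claim with $\rho=\Theta^1$ and $v=\Theta/\rho$.
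\end{proof}

\section{Estimates for periodic functions}
The lemmas of this section are independent of the system, and their constants are absolute.

\subsection{Velocity averaging}
Let $0<s\le1/4$ and $I=\pm[s,2s]$. For a function $g(\xi,x)$ on $I\times\R^3$, periodic in $x$, put
\[
|g|_*(x)=\sup_I|g(\cdot,x)|+\operatorname{Var}_Ig(\cdot,x),\qquad\|g\|_*=\big\||g|_*\big\| .
\]

\begin{lemma}\label{average}
Assume that $\partial_1f+\xi\partial_3f=\partial_2g+\partial_3h+\dv R$ for almost every $\xi\in I$. Let $W=\int_I\psi(\xi)f\,d\xi$ with $|\psi|\le2$. Then there is a potential $\Phi$ with
\[
\|\partial_2\Phi-W\|\lesssim s^{-0.001}\|h\|_*+\Xi,\qquad
\|\partial_1\Phi\|+\|\partial_3\Phi\|\lesssim s^{-0.001}\|g\|_*+\Xi,
\]
where $\Xi=s^{5/2}\|f\|_*+s^{-6}\big(\int_I\|R\|^2d\xi\big)^{1/2}$.
\end{lemma}
\begin{proof}
Let $r=4000$. On the unit interval $BV\subset H^{1/2-1/r}\subset L^r$. After rescaling $I$, Parseval's identity for functions with values in $H^{1/2-1/r}$ shows that the Fourier coefficients in $x$ satisfy
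\begin{equation}\label{parseval}
\sum_k\|\hat g(\cdot,k)\|_{L^r(I)}^2\lesssim\|g\|_*^2 ,
\end{equation}
and likewise for $h$. We put $\Phi=\langle W\rangle x_2+\sum_{k\ne0}\hat\Phi(k)e^{ik\cdot x}$ and write $k'=(k_1,k_3)$.

If $|k'|\le s^2|k|$, let $\hat\Phi=\hat W/(ik_2)$. Then $|k'||\hat\Phi|\le2s^2|\hat W|$, and $\|W\|\le2s\|f\|_*$.

If $|k'|>s^2|k|$, let $d(\xi)=k_1+\xi k_3$. Set $\xi_k=-k_1/k_3$ if $|k_3|\ge|k_1|$, and $\xi_k=0$ otherwise. In both cases $|d(\xi)|\ge|k'||\xi-\xi_k|/3$ on $I$. With $I_k=\{\xi\in I:|\xi-\xi_k|\ge s^4\}$ we define $\hat\Phi=-i\int_{I_k}\psi\hat g/d$. The equation gives
\[
\hat W-ik_2\hat\Phi=\int_{I\setminus I_k}\psi\hat f+\int_{I_k}\psi\,\frac{k_3\hat h+k\cdot\hat R}{d}.
\]
By H\"older's inequality $|k'||\hat\Phi|\lesssim s^{-4/r}\|\hat g\|_{L^r(I)}$ and
\[
|\hat W-ik_2\hat\Phi|\lesssim s^2\|\hat f\|_{L^2(I)}+s^{-4/r}\|\hat h\|_{L^r(I)}+s^{-6}\|\hat R\|_{L^2(I)} .
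\]
We square, sum over $k$ and use \eqref{parseval}.
\end{proof}

\subsection{Lipschitz truncation}
\begin{lemma}\label{trunc}
Let $0<\kappa\le1$, let $W$ be periodic with $|W|\le s$, and let $\Phi$ be a potential with
\begin{equation}\label{tr}
\|\partial_2\Phi-W\|+\kappa\|\partial_1\Phi\|+\kappa\|\partial_3\Phi\|\le B .
\end{equation}
Then there is a potential $\Phi'$ with $|\nabla\Phi'|\le Cs/\kappa$ which satisfies \eqref{tr} with $CB$ in place of $B$.
\end{lemma}
\begin{proof}
After a dilation of $x_1$ and $x_3$ we may take $\kappa=1$. The Hardy--Littlewood maximal operator $\mathcal M$ of $\R^3$ is bounded for $\|\cdot\|$. The periodic set $Z=\{\mathcal M|\nabla\Phi|>2s\}$ lies in $\{\mathcal M|\nabla\Phi-We_2|>s\}$, so $s\|\one_Z\|\le CB$. If $Z$ has full measure, take $\Phi'=0$.

Otherwise let $Z'$ be the set of Lebesgue points of $\Phi$ outside $Z$. The standard inequality $|\Phi(x)-\Phi(x')|\le C|x-x'|(\mathcal M|\nabla\Phi|(x)+\mathcal M|\nabla\Phi|(x'))$ shows that $\Phi$ is $Cs$-Lipschitz on $Z'$. Put $\Phi'(x)=\inf_{x'\in Z'}(\Phi(x')+Cs|x-x'|)$. This is a potential, because $Z'$ is periodic and $\Phi(\cdot+\gamma)-\Phi$ is constant for $\gamma\in\Gamma$. Almost everywhere on $Z'$ we have $\nabla\Phi'=\nabla\Phi$, and on $Z$ both $\nabla\Phi'$ and $W$ are $O(s)$.
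\end{proof}

\subsection{Three transport equations in different coordinates}
Let $\varphi$ be a nonzero real radial Schwartz function whose Fourier transform is supported in $\{1\le|k|\le2\}$. Put $\varphi_r=r^{-3}\varphi(\cdot/r)$ and $\Delta_rf=\varphi_r*f$. For periodic $f$ and $g$ Parseval's identity gives
\begin{equation}\label{LP}
\int_0^\infty\|\Delta_rf\|^2\frac{dr}r=c\,\|f-\langle f\rangle\|^2,\qquad
\int_0^\infty\|r\dv\Delta_rg\|^2\frac{dr}r\lesssim\|g\|^2 ,
\end{equation}
with $c>0$. The next lemma is proved in the Appendix.

\begin{lemma}\label{square}
Let $Y=\mathrm{id}-\Psi$ be as in Lemma \ref{piola}, and let $\Psi$ have Lipschitz constant at most $\vartheta\le1/2$. If $f\circ Y$ and $f_0$ are $\Gamma$-periodic, then
\[
\int_0^\infty\|(\Delta_rf)\circ Y-\Delta_rf_0\|^2\frac{dr}r\lesssim\vartheta^2\|f\|^2+\|f\circ Y-f_0\|^2 .
\]
\end{lemma}

\begin{lemma}\label{three}
There is $\vartheta_0>0$ with the following property. Let $0<h\le1$, and let $H$ be a potential with Lipschitz constant $\vartheta\le\vartheta_0$. For $j=-1,0,1$ put
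\[
Y_j(y)=y+jhH(y)e_2,\qquad A_j=e_1+j^2h^2e_2+jhe_3 .
\]
If $A_j\cdot\nabla f_j=\dv g_j$, where $f_j\circ Y_j$ and $g_j\circ Y_j$ are $\Gamma$-periodic $L^2$ functions, then
\[
\|f_0-\langle f_0\rangle\|\lesssim\sum_j\big(\|f_j\circ Y_j-f_0\|+h^{-2}\|g_j\|\big).
\]
\end{lemma}
\begin{proof}
Subtracting the same constant from all $f_j$, we may assume $\langle f_0\rangle=0$. Fix $r>0$ and put $u=\Delta_rf_0$ and
\[
m(r)=\sum_j\big(\|(\Delta_rf_j)\circ Y_j-u\|+h^{-2}\|r\dv\Delta_rg_j\|\big).
\]
The maps $S_j^\sigma(y)=Y_j^{-1}(Y_j(y)+\sigma A_j)$ are uniformly bi-Lipschitz and commute with the lattice translations. The transport equation gives $\|\Delta_rf_j(\cdot+\sigma A_j)-\Delta_rf_j\|\le|\sigma|\|\dv\Delta_rg_j\|$. Hence
\begin{equation}\label{inv}
\|u\circ T-u\|\lesssim m(r)
\end{equation}
for $T=S_j^\sigma$ with $|\sigma|\le r/h^2$, and then for every composition $T$ of at most six such maps.

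We construct compositions that are close to three translations. The point $y'=S_j^\sigma(y)$ satisfies
\begin{equation}\label{flow}
y'=y+\sigma A_j+jh\big(H(y)-H(y')\big)e_2=y+\sigma e_1+O(h|\sigma|).
\end{equation}
Thus $T_1=S_0^r$ is the translation by $re_1$, and $T_3=S_0^{-r/h}\circ S_1^{r/h}$ satisfies $T_3(y)=y+r(e_3+he_2)+O(\vartheta r)$.

Next let $\sigma=r/(4h^2)$ and $L_\pm=S_0^{-2\sigma}\circ S_{\mp1}^\sigma\circ S_{\pm1}^\sigma$. Using \eqref{flow} twice we find
\[
L_\pm(y)=y+\big(2h^2\sigma\pm hH_2(y)+O(\vartheta h^2\sigma)\big)e_2,
\]
where $H_2(y)=H(y)-2H(y+\sigma e_1)+H(y+2\sigma e_1)$. The function $H_2$ has Lipschitz constant at most $4\vartheta$, and $|L_+(y)-y|\lesssim h\sigma$. So the two terms $\pm hH_2$ cancel in $T_2=L_-\circ L_+$ up to $O(\vartheta h^2\sigma)$. With $b_1=e_1$, $b_2=e_2$ and $b_3=e_3+he_2$ we have shown that
\[
T_i(y)=y+rb_i+O(\vartheta r)\qquad(i=1,2,3).
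\]

The frequencies of $u$ satisfy $1\le r|k|\le2$. Therefore the supremum of $r|\nabla u|$ over the ball of radius $3r$ about $y$ is bounded by the convolution of $|u|$ with a kernel of bounded integral. For small $\vartheta$ this gives $\|u\circ T_i-u(\cdot+rb_i)\|\lesssim\vartheta\|u\|$. Moreover $|rk\cdot b_i|\le2\sqrt2<\pi$, so Parseval's identity yields $\|u\|\lesssim\sum_i\|u(\cdot+rb_i)-u\|$. Together with \eqref{inv} we get $\|u\|\lesssim m(r)+\vartheta\|u\|$, and hence $\|\Delta_rf_0\|\lesssim m(r)$.

We square and integrate against $dr/r$. By \eqref{LP} and Lemma \ref{square},
\[
\|f_0\|\lesssim\sum_j\big(\vartheta\|f_j\|+\|f_j\circ Y_j-f_0\|+h^{-2}\|g_j\|\big).
\]
Since $\|f_j\|\lesssim\|f_0\|+\|f_j\circ Y_j-f_0\|$, the claim follows for small $\vartheta_0$.
\end{proof}

\section{A priori estimates for the potentials}
We return to the sequence of Section 3. In Sections 5 and 6 the symbols $\|\cdot\|$ and $\|\cdot\|_*$ include the upper limit as $n\to\infty$, and pointwise bounds are uniform in $n$. The lemmas of Section 4 are applied for each $n$. All errors will be measured by
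\[
E=\|\omega^q\|=\Big(\int\omega^{2q}\,d\nu\Big)^{1/2},\qquad q=2.01 .
\]
If $\one_s$ denotes the indicator function of $\{|w|\ge s\}$, then
\begin{equation}\label{cheb}
\|\omega^k\one_s\|\le s^{k-q}E\quad(k=0,1,2),\qquad\|\omega^3\|\le E .
\end{equation}

\begin{definition}\label{defA}
Let $0<\beta\le\alpha$ and $1-\alpha+\beta\ge0.01$. We say that $\A(\alpha,\beta)$ holds if the following is true. For every dyadic $s<\delta$, for $I=\pm[s,2s]$ and for $\psi(\xi)\in\{1,\xi/s\}$ there are potentials $\Phi$ such that, with $W=\int_I\psi\chi_\xi(w)\,d\xi$,
\begin{equation}\label{A}
\|\partial_2\Phi-W\|\lesssim s^{-\beta}E,\qquad\|\partial_1\Phi\|+\|\partial_3\Phi\|\lesssim s^{-\alpha}E,\qquad|\nabla\Phi|\lesssim s^{1-\alpha+\beta}.
\end{equation}
The same is required with $z$ in place of $w$ and with $x_1$ and $x_2$ exchanged.
\end{definition}

\subsection{Potentials for the coupling terms}
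For dyadic $\tau<\delta$ let $S(k)=\sum\sigma^k$, summed over the dyadic $\sigma\in[\tau,\delta)$. For each fixed exponent we have $S(k)\lesssim1$ if $k>0$ and $S(k)\lesssim\tau^k$ if $k<0$. We write $\nabla'=(\partial_2,\partial_3)$.

\begin{lemma}\label{corr}
Assume $\A(\alpha,\beta)$ and let $\tau<\delta$ be dyadic. For $j=1,2$ there are potentials $P_j$ with $|\nabla P_j|\lesssim\delta^{0.01}$ and functions $Z_j$ with $|Z_j-z^j|\le\tau^j$ and $|Z_1|\le\omega$, such that
\begin{align}
\|\nabla P_j-Z_je_1\|&\lesssim S(j-1-\alpha)E,\label{P1}\\
\|D_j\|&\lesssim\big(S(j-1-\beta)+S(j-1+1/q-\alpha)\big)E,\label{P2}
\end{align}
where $D_j=|\partial_1P_j-Z_j|+\omega|\nabla'P_j|$.
\end{lemma}
\begin{proof}
Put $Z_j=\int_{|\xi|\ge\tau}j\xi^{j-1}\chi_\xi(z)\,d\xi$. Let $P_j$ be the sum of the functions $j\sigma^{j-1}\Phi$ over the dyadic intervals $\pm[\sigma,2\sigma]$ with $\tau\le\sigma<\delta$. Here $\Phi$ is the potential for $z$ that belongs to the interval and to $\psi=(\xi/\sigma)^{j-1}$. All claims follow by summing \eqref{A}, except the bound for $\omega|\nabla'P_j|$.

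For this term we use $|\nabla\Phi|\lesssim\sigma^{1-\alpha}$ and distinguish the cases $\omega\le\sigma^{1/q}$ and $\omega>\sigma^{1/q}$. We obtain
\[
\omega|\nabla'\Phi|\lesssim\sigma^{1/q}|\nabla'\Phi|+\sigma^{(1-q)/q}\,\omega^q\,\sigma^{1-\alpha}.
\]
Both terms have norm $O(\sigma^{1/q-\alpha}E)$, and summation gives \eqref{P2}.
\end{proof}

\subsection{Improvement of the exponents}
\begin{lemma}\label{boot}
If $\delta$ is small enough, then $\A(0.41,\,0.001)$ holds.
\end{lemma}
\begin{proof}
We prove in turn $\A(1.02,\,0.03)$, $\A(0.7,\,0.03)$ and $\A(0.41,\,0.001)$. By symmetry it suffices in each round to treat $w$. Fix $s$, $I$ and $\psi$.

For $\xi\in I$ the function $\chi_\xi(w)$ vanishes unless $|w|\ge s$, and then $|\xi|\le2\omega$. For a function $\phi$ that is smooth in $\xi$ we have
\begin{equation}\label{bv}
|\chi_\xi\phi|_*\lesssim\one_s\sup_I\big(|\phi|+s|\partial_\xi\phi|\big),\qquad\text{in particular}\quad|\chi_\xi O_k|_*\lesssim\one_s\omega^k .
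\end{equation}
In every use of Lemma \ref{average} we will have $|f|_*\lesssim\one_s$, and the term containing $R$ tends to zero by dominated convergence. So the upper limit of $\Xi$ is $O(s^{5/2-q}E)=O(E)$.

\emph{First round.} Equation \eqref{kin} has the form required in Lemma \ref{average} with $f=\chi_\xi\rho$, $g=-fv_2$ and $h=-f(v_3-\xi)$. By \eqref{vel}, \eqref{bv} and \eqref{cheb},
\[
\|g\|_*\lesssim s^{-1.01}E,\qquad\|h\|_*\lesssim s^{-0.01}E,\qquad\int_I\psi f\,d\xi=W+O(\omega^3).
\]
Lemma \ref{average}, followed by Lemma \ref{trunc} with $\kappa=s^{0.99}$, gives $\A(1.02,\,0.03)$.

\emph{Second and third round.} We deduce $\A(\alpha',\beta')$ from $\A(\alpha,\beta)$ for the following values:
\[
\begin{array}{c|c|c}
(\alpha,\beta)&m&(\alpha',\beta')\\\hline
(1.02,\ 0.03)&4/3&(0.7,\ 0.03)\\
(0.7,\ 0.03)&2&(0.41,\ 0.001)
\end{array}
\]
Since $1/q>0.4975$, both rows satisfy
\begin{equation}\label{numbers}
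\begin{gathered}
\max\{q-2,\ q-m,\ m\beta,\ m(\alpha-1/q)\}\le\alpha'-0.001,\\
m\alpha-1\le\alpha',\qquad m(\alpha-1)\le\beta' .
\end{gathered}
\end{equation}
Let $\tau$ be the largest dyadic number not exceeding $s^m$, take $P_1,P_2$ from Lemma \ref{corr}, and put
\[
y=(x_1,\ x_2-c_0P_1,\ x_3-c_3P_2).
\]
For small $\delta$ Lemma \ref{piola} applies. In the variables $y$ equation \eqref{kin} has the form required in Lemma \ref{average} with
\[
f=\chi_\xi\rho/J,\qquad g=-f\,v\cdot\nabla y_2,\qquad h=-f\,(v\cdot\nabla y_3-\xi).
\]
Here $J$ does not depend on $\xi$, and $v\cdot\nabla P_j=\partial_1P_j+v_2\partial_2P_j+v_3\partial_3P_j$. From \eqref{vel} and \eqref{bv} we get
\[
|g|_*\lesssim\one_s(\omega^2+\tau+D_1),\qquad|h|_*\lesssim\one_s(\omega^3+\tau^2+D_2).
\]
Hence, by \eqref{cheb}, \eqref{P2} and \eqref{numbers},
\begin{align*}
\|g\|_*&\lesssim\big(s^{2-q}+\tau s^{-q}+\tau^{-\beta}+\tau^{1/q-\alpha}\big)E\lesssim s^{0.001-\alpha'}E,\\
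\|h\|_*&\lesssim\big(1+\tau^2s^{-q}+S(1-\beta)+S(1+1/q-\alpha)\big)E\lesssim E .
\end{align*}
Let $\tilde W=\int_I\psi f\,d\xi$, so that $|\tilde W|\lesssim s\one_s$ and $J\tilde W=W+O(\omega^3)$. Lemma \ref{average} and Lemma \ref{trunc} with $\kappa=s^{\alpha'-\beta'}$ give a potential $\tilde\Phi(y)$ that satisfies \eqref{A} in the variables $y$, with $\tilde W,\alpha',\beta'$ in place of $W,\alpha,\beta$.

We put $\Phi(x)=\tilde\Phi(y(x))$ and write $\tilde\Phi_i=\partial\tilde\Phi/\partial y_i$. The Lipschitz bound in \eqref{A} carries over to $\Phi$. We have $\partial_2\Phi=\tilde\Phi_2\,\partial_2y_2-c_3\tilde\Phi_3\,\partial_2P_2$ and $\partial_2y_2=J+O(|\nabla'P_2|)$. Since $\nabla\tilde\Phi$ is bounded,
\[
|\partial_2\Phi-W|\lesssim|\tilde\Phi_2-\tilde W|+\omega^3+|\nabla'P_2| .
\]
By \eqref{P1} and \eqref{numbers} the norm of the right hand side is $O((s^{-\beta'}+S(1-\alpha))E)=O(s^{-\beta'}E)$. For $i=1,3$ the chain rule gives
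\begin{align*}
|\partial_i\Phi|&\lesssim|\tilde\Phi_1|+|\tilde\Phi_3|+|\tilde\Phi_2||\nabla P_1|\\
&\lesssim|\tilde\Phi_1|+|\tilde\Phi_3|+|\tilde\Phi_2-\tilde W|+s\omega\one_s+s|\nabla P_1-Z_1e_1| .
\end{align*}
Thus $\|\partial_i\Phi\|\lesssim(s^{-\alpha'}+s^{2-q}+s\tau^{-\alpha})E\lesssim s^{-\alpha'}E$, again by \eqref{numbers}. This proves $\A(\alpha',\beta')$.
\end{proof}

\section{Estimate of the level sets}
The term $c_1\xi z$ in \eqref{vel} is as large as $p\xi^2$. To remove it we need coordinates that depend on the level $\xi$, and this is the purpose of Lemma \ref{three}. Put $N(s)=\nu(\omega>s)^{1/2}$.

\begin{lemma}\label{level}
If $\delta$ is small enough, then for every dyadic $s<\delta$ and every integer $L\ge1$
\begin{equation}\label{lev}
N(s)\lesssim\big(L^{-1/2}+\delta^{0.01}\big)N(s/2)+L^2s^{-2.003}E .
\end{equation}
\end{lemma}
\begin{proof}
We estimate $\nu(w>s)^{1/2}$. The sets $\{w<-s\}$ and $\{\pm z>s\}$ are treated in the same way.

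Split $(s/2,s)$ into $L$ open intervals of equal length. One of them has mass at most $N(s/2)^2/L$ for the first marginal of $\nu$. With $h=s/(8L)$ we choose levels $\xi_j=\xi_0+jh$, $j=-1,0,1$, in this interval which are not atoms of that marginal. The functions $\chi_j=\chi_{\xi_j}(w)$ satisfy
\begin{equation}\label{close}
\|\chi_j\|\le N(s/2),\qquad\|\chi_j-\chi_0\|\le L^{-1/2}N(s/2).
\end{equation}

We apply Lemma \ref{corr} with $(\alpha,\beta)=(0.41,\,0.001)$ and $\tau=s^3$. Since $\alpha<1/q$, we get $\|D_1\|+\|D_2\|\lesssim s^{-0.003}E$. Define
\[
y^j=\big(x_1,\ x_2-(c_0+c_1\xi_j)P_1-c_2P_2,\ x_3-c_3P_2\big),\qquad A(\xi)=(1,p\xi^2,\xi).
\]
Where $\chi_j\ne0$, formula \eqref{vel} at $\xi=\xi_j$ gives
\[
(v\cdot\nabla)y^j=A(\xi_j)+O(\omega^3+\tau+D_1+D_2).
\]
Let $f_j$ be $\chi_j\rho/\det\nabla y^j$, regarded as a function of $y^j$. By Lemma \ref{piola}, \eqref{kin} and \eqref{cheb},
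\[
A(\xi_j)\cdot\nabla f_j=\dv g_j,\qquad\|g_j\|\lesssim s^{-0.003}E,\qquad f_j\circ y^j=\big(1+O(\delta^{0.01})\big)\chi_j .
\]

Now $A(\xi_j)=A(\xi_0)+j^2h^2pe_2+jhA'(\xi_0)$ and $y^j=y^0-jhc_1P_1e_2$. The vectors $A(\xi_0)$, $pe_2$, $A'(\xi_0)$ form a basis, and the change to this basis is bounded together with its inverse, because $|p|\gtrsim1$. In this basis Lemma \ref{three} applies, with $H=-c_1P_1/p$ regarded as a function of $y^0$. Using \eqref{close} we obtain
\[
\|\chi_0-\langle f_0\rangle\|\lesssim\big(L^{-1/2}+\delta^{0.01}\big)N(s/2)+h^{-2}s^{-0.003}E .
\]
The variance of $\chi_0$ converges to $m_0(1-m_0)$, where $m_0=\nu(w>\xi_0)\le1/2$ by \eqref{median}. So the square of the left hand side is at least $m_0/2\ge\nu(w>s)/2$.
\end{proof}

\section{Compactness of approximate solutions}
\begin{theorem}\label{compact}
Let Assumptions \ref{ass} hold. There is $\delta_0>0$, depending only on the system and on $\Rc$, with the following property. If $U_n:G\to\Rc$ satisfies \eqref{H} and generates the Young measure $(\nu_x)$, then for almost every $x$ either $\nu_x$ is a Dirac mass or its support has diameter greater than $\delta_0$.

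In particular, every sequence which satisfies \eqref{H} and takes values in a subset of $\Rc$ of diameter at most $\delta_0$ is precompact in $L^1_{loc}(G)$.
\end{theorem}
\begin{proof}
Let $\nu$ be as in Section 3. The sum of $s^{2q}$ over the dyadic $s<\omega$ is comparable to $\omega^{2q}$. Hence $E^2$ is comparable to $\sum_{s<\delta}s^{2q}N(s)^2$. We square \eqref{lev}, multiply by $s^{2q}$ and sum over the dyadic $s<\delta$. Since $2q-4.006=0.014$, this gives
\[
E^2\le C\big(L^{-1}+\delta^{0.02}+L^4\delta^{0.014}\big)E^2,
\]
where $C$ does not depend on $L$, $\delta$ or $\nu$. We choose first $L$ large and then $\delta$ small. Then $E=0$, so $\nu$ is a Dirac mass. Lemma \ref{local} now gives the first claim. The second follows because a bounded sequence whose Young measure consists of Dirac masses converges in $L^1_{loc}$.
\end{proof}

For a state $\bar U=(\bar w,\bar z)\in\Rc$ let $\eta_{\bar U}$ solve \eqref{goursat} with the data $(w-\bar w)^2$ on $z=\bar z$ and $(z-\bar z)^2$ on $w=\bar w$. It has a nondegenerate minimum at $\bar U$. We decrease $\delta_0$ so that, within distance $\delta_0$ of $\bar U$, the entropy $\eta_{\bar U}$ has a positive definite Hessian and is comparable to $|U-\bar U|^2$.

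\section{Existence for the system of conservation laws}
\begin{definition}\label{entropy}
A measurable function $U:(0,T)\times\R^2\to\Rc$ is an \emph{entropy solution} of \eqref{pde} if
\[
\int_0^T\!\!\int_{\R^2}Q(U)\cdot\nabla_{t,X}\phi+\int_{\R^2}\eta(U_0)\phi(0,\cdot)\ge0
\]
for all nonnegative $\phi\in C_c^\infty([0,T)\times\R^2)$ and all entropy currents $Q$ with $D^2\eta\ge0$ on $\Rc$.
\end{definition}
The affine entropies show that an entropy solution is a weak solution.

\subsection{The regularized problem}
We consider
\begin{equation}\label{visc}
\partial_tU_\veps+\partial_{X_1}F_1(U_\veps)+\partial_{X_2}F_2(U_\veps)=\veps\Delta_XU_\veps,\qquad U_\veps(0,\cdot)=U_{0\veps},
\end{equation}
where $U_{0\veps}\to U_0$ almost everywhere along a sequence $\veps\to0$. We use Murat's lemma \cite{Mu} in the following form. Suppose that a sequence is bounded in $W^{-1,\infty}_{loc}$ and is the sum of a precompact sequence in $H^{-1}_{loc}$ and a locally bounded sequence of measures. Then it is precompact in $H^{-1}_{loc}$.

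\begin{lemma}\label{reg}
Let $U_\veps$ be smooth solutions of \eqref{visc} with values in a compact set $K\subset\Rc$ on which some entropy has a positive definite Hessian. Then \eqref{H} holds, and every almost everywhere limit of $U_\veps$ is an entropy solution.
\end{lemma}
\begin{proof}
For every entropy current,
\[
\dv Q(U_\veps)=\veps\Delta_X\eta(U_\veps)-\veps\sum_iD^2\eta(\partial_{X_i}U_\veps,\partial_{X_i}U_\veps).
\]
With the strictly convex entropy and a cut-off function we see that $\veps|\nabla_XU_\veps|^2$ is bounded in $L^1_{loc}$. So for every $\eta$ the first term on the right tends to zero in $H^{-1}_{loc}$ and the second is bounded in $L^1_{loc}$. Murat's lemma gives \eqref{H}. If $D^2\eta\ge0$, the second term is nonpositive, and Definition \ref{entropy} follows in the limit.
\end{proof}

Theorem \ref{compact} and Lemma \ref{reg}, with the entropy $\eta_{\bar U}$, give the following.

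\begin{cor}
Let Assumptions \ref{ass} hold. If smooth solutions of \eqref{visc} take values in a fixed subset of $\Rc$ of diameter at most $\delta_0$, then a subsequence converges in $L^1_{loc}$ to an entropy solution of \eqref{pde}.
\end{cor}

\subsection{Systems with straight wave curves}
For the systems of Temple \cite{Te} the hypothesis on the values follows from invariant regions as in \cite{CCS}. Example \ref{ex} belongs to this class.

\begin{theorem}\label{existence}
Let Assumptions \ref{ass} hold, and let the level curves of $w$ and $z$ near $\Rc$ be straight lines in the conserved variables. There is $c_*>0$ such that the following holds for $0<T\le\infty$ and measurable $U_0:\R^2\to\Rc$. If the essential range of $U_0$ on each disc of radius $c_*T$ has diameter at most $\delta_0$, then \eqref{pde} has an entropy solution on $(0,T)\times\R^2$. It is the limit in $L^1_{loc}$ of a sequence of solutions of \eqref{visc}.

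In particular there is a global entropy solution whenever the oscillation of $U_0$ is at most $\delta_0$.
\end{theorem}
\begin{proof}
In the conserved variables $\Rc$ is a quadrilateral with angles less than $\pi$, so it is convex. The same holds for a slightly larger rectangle. Let $l_c$ be the unit normal of the segment $\{w=c\}$ which points towards larger $w$, and let $\ell_c$ be the affine function with gradient $l_c$ that vanishes on this segment. Then $\ell_c/(w-c)$ is smooth and positive. On the segment $\partial_z(l_c\cdot F_i)=\mu_i\,l_c\cdot U_z=0$. Hence $l_c\cdot F_i=const+V_{c,i}\,\ell_c$ with smooth $V_c=(V_{c,1},V_{c,2})$, and $|V_c|\le c_*$ for a constant $c_*$.

Let $U_{0\veps}$ be a mollification of $U_0$ in the conserved variables. As long as $U_\veps$ stays in the larger rectangle, $\ell=\ell_c(U_\veps)$ solves the linear equation
\begin{equation}\label{lin}
\partial_t\ell+\sum_i\partial_{X_i}\big(V_{c,i}(U_\veps)\ell\big)=\veps\Delta_X\ell .
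\end{equation}
The same holds for the affine functions $\ell'_c$ that belong to $z$. By the maximum principle, applied to the four sides, $U_\veps$ stays in $\Rc$ and therefore exists for all times.

The Hessian of $\eta=\int_{w_-}^w\ell_c\,dc+\int_{z_-}^z\ell'_c\,dc$ is a combination of $\nabla w\otimes\nabla w$ and $\nabla z\otimes\nabla z$ with positive coefficients. By \eqref{goursat} it is an entropy, and Lemma \ref{reg} applies with $K=\Rc$.

Pass to a subsequence that generates a Young measure $\nu$. The positive part of $\ell$ is a subsolution of \eqref{lin}. Its weak limit $m=\int\ell_c^+\,d\nu$ therefore satisfies $\partial_tm+\sum_i\partial_{X_i}j_i\le0$ with $|j|\le c_*m$ and with initial value $\ell_c^+(U_0)$. Suppose that $T<\infty$ and $w(U_0)\le c$ on the disc $|X-X_0|<c_*T$. Integration over truncated cones then gives $m=0$ almost everywhere in $\{|X-X_0|<c_*(T-t)\}$. Lower bounds for $w$ and bounds for $z$ propagate in the same way.

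Countably many such cones cover $(0,T)\times\R^2$. So the support of $\nu$ has diameter at most $\delta_0$ almost everywhere. For $T=\infty$ we use this for all integers $T$. By Theorem \ref{compact} the subsequence converges strongly, and by Lemma \ref{reg} the limit is an entropy solution.
\end{proof}

\section{Decay of periodic solutions}
The scaling argument of Chen and Frid \cite{CF} turns compactness into decay. Straight wave curves are not needed here.

\begin{theorem}
Let Assumptions \ref{ass} hold, and replace $\Rc$ by a subrectangle of diameter at most $\delta_0$. Let $U$ be a global entropy solution which is periodic in $X$, and let $\bar U$ be the mean of $U_0$ in the conserved variables. Then $U(t,\cdot)\to\bar U$ in $L^2_{loc}(\R^2)$ as $t\to\infty$ outside a null set of times.
\end{theorem}
\begin{proof}
Let $U_n(t,X)=U(nt,nX)$. For a convex entropy the distributions $\dv Q(U_n)$ are nonpositive and bounded in $W^{-1,\infty}$, so they are locally bounded measures. Every entropy is a difference of convex ones. Murat's lemma gives \eqref{H}, and by Theorem \ref{compact} the sequence $U_n$ is precompact in $L^1_{loc}$.

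By periodicity and conservation $U_n$ converges weakly to $\bar U$. So it converges strongly, and $\bar U\in\Rc$. The integral of $\eta_{\bar U}(U(t,\cdot))$ over a period is essentially nonincreasing in $t$, and its average over $(n,2n)$ tends to zero. Since $\eta_{\bar U}$ is comparable to $|U-\bar U|^2$, the claim follows.
\end{proof}

\section{Appendix}
\begin{proof}[Proof of Lemma \ref{square}]
We use the $T(1)$ theorem for square functions \cite{CJ}. Let $K_r$, $r>0$, be integral operators on $\R^3$ whose kernels are Lipschitz and satisfy
\begin{equation}\label{kernel}
|k_r(y,y')|+r|\nabla_{y,y'}k_r(y,y')|\le Br^{-3}\big(1+|y-y'|/r\big)^{-4}.
\end{equation}
Assume that $\int_0^{r_0}\int_{|y-y_0|<r_0}|K_r1|^2\,dy\,dr/r\le B^2r_0^3$ for all $y_0$ and $r_0$. The theorem states that
\begin{equation}\label{T1}
\int_0^\infty\|K_ru\|_{L^2(\R^3)}^2\frac{dr}r\le CB^2\|u\|_{L^2(\R^3)}^2 .
\end{equation}

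We take $k_r(y,y')=\varphi_r(Y(y)-Y(y'))-\varphi_r(y-y')$. The two arguments of $\varphi_r$ differ by at most $\vartheta|y-y'|$, and $|\nabla Y-\mathrm{Id}|\le\vartheta$. The mean value theorem gives \eqref{kernel} with $B=C\vartheta$.

Let $J=\det\nabla Y$. Since $\int\varphi=0$, we have $K_r1=(\Delta_rb_0)\circ Y$ with $b_0=(J^{-1}-1)\circ Y^{-1}$ and $|b_0|\lesssim\vartheta$. For bounded $b_0$ the measure $|\Delta_rb_0|^2\,dy\,dr/r$ is a Carleson measure with constant $C\|b_0\|_{L^\infty}^2$, and this property is preserved by the bi-Lipschitz map $Y$. So \eqref{T1} holds with $B=C\vartheta$.

The operators $K_r$ commute with the lattice translations. For periodic $u$ we apply \eqref{T1} to the restriction of $u$ to a large ball, keep $r$ in a compact subinterval of $(0,\infty)$, and divide by the volume of the ball. Letting first the ball and then the interval grow, we obtain \eqref{T1} for the norm $\|\cdot\|$.

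Finally, with $u=J\,(f\circ Y)$ a change of variables gives
\[
(\Delta_rf)\circ Y-\Delta_rf_0=K_ru+\Delta_r(u-f_0).
\]
We have $\|u\|\lesssim\|f\|$ and $\|u-f_0\|\lesssim\vartheta\|f\|+\|f\circ Y-f_0\|$. The claim follows from \eqref{T1} and \eqref{LP}.
\end{proof}

\end{document}
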